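# Irrational coefficients of mock modular forms without complex multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bruinier, Ono and Rhoades proved that a harmonic Maass form which is good for a CM newform has algebraic holomorphic coefficients. They expected transcendence for other newforms. For elliptic curves, this converse is a question of Katz. We prove its irrationality form for every non-CM curve in several infinite families, including all curves over $\mathbb Q$ with rational 2-torsion group $(\mathbb Z/2)^2$, and $X_0(11)$. The proof excludes a quadratic relation between periods and quasi-periods by estimating a resultant built from determinants of theta functions.

## 1. Introduction

Let $\Lambda\subset\mathbb C$ be a lattice of covolume $A$, and let $\eta$ be the quasi-period map of its Weierstrass zeta function. By Legendre's relation there is a unique number $S(\Lambda)$ such that
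$$\eta(\omega)=S(\Lambda)\,\omega+\frac{\pi}{A}\,\bar\omega\qquad(\omega\in\Lambda).\tag{1}$$
It is the value at $\Lambda$ of the non-holomorphic Eisenstein series of weight two. If $\Lambda$ is the period lattice of $E:y^2=4x^3-g_2x-g_3$, we also write $S(E)$.

Suppose $\Lambda=\bar\Lambda$. Let $\Omega^+,\Omega^->0$ be minimal with $\Omega^+,\,i\Omega^-\in\Lambda$. Then
$$2S(\Lambda)=\frac{\eta(\Omega^+)}{\Omega^+}+\frac{\eta(i\Omega^-)}{i\Omega^-}.\tag{2}$$
Rationality of $S$ is therefore a *quadratic* relation between periods and quasi-periods.

Following [BOR], a harmonic Maass form $f$ of weight $2-k$ is *good* for a newform $g$ of weight $k$ if its principal part at $\infty$ is defined over the coefficient field of $g$, its other principal parts are constant, and $\xi_{2-k}f=g/\|g\|^2$. Write $c_f^+(n)$ for the coefficients of its holomorphic part. When $g$ belongs to an elliptic curve $E/\mathbb Q$, these coefficients generate $\mathbb Q(S(E))$; see §6.

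### Known results

If $g$ has complex multiplication, the $c_f^+(n)$ are algebraic [BOR]. They lie in the coefficient field of $g$ [Ca], and there are explicit constructions [ELS]. Similarly, $S(E)$ is algebraic for a CM curve over $\overline{\mathbb Q}$, and Katz [Ka] asked whether this characterizes CM curves. Brown [Br] and Fonseca [Fo] expressed the coefficients through single-valued periods. Transcendence is expected in the non-CM case [BOR, AGOR, Fo].

The theorems of Schneider, Masser [Ma] and Wüstholz concern linear relations between periods. Chudnovsky [Ch] proved that the periods and quasi-periods generate a field of transcendence degree at least two. None of these excludes a rational value in (2).

The strongest previous result I know is due to Baldi, Binyamini and Urbanik [BBU, §2.2]. In families such as $y^2=x(x-1)(x-t)$, they exclude unexpected period relations over $\mathbb Q$ of bounded degree for a density-one set of integers $t$. This gives irrationality of $S$ for those $t$, but does not decide it for any prescribed curve. To my knowledge, irrationality was not known for any explicitly given non-CM curve.

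### New results

**Theorem 1.** *Let $E/\mathbb Q$ be an elliptic curve without complex multiplication. Suppose that some curve $\mathbb Q$-isogenous to $E$ has one of the following:*

- *(a) three rational points of order two;*
- *(b) a rational point of order two and negative discriminant;*
- *(c) a rational isogeny of odd prime degree and positive discriminant;*
- *(d) a rational cyclic isogeny of degree 25.*

*Then $S(E)$ is irrational.*

There is no exceptional set and no condition on the height of $E$. For these curves we obtain converses, in rational form, to Theorems 1.3 and 1.4 of [BOR].

**Corollary 2.** *Let $g=\sum a_nq^n$ be the newform of a curve as in Theorem 1, and let $f$ be good for $g$. For every $n\ge1$,*
$$c_f^+(n)\in\mathbb Q\iff a_n=0 .$$
*In particular $c_f^+(1)$ is irrational.*

**Corollary 3.** *For $N=11,14,15,17,20,21,24$, the Kloosterman–Bessel series*
$$2\pi\sum_{c>0,\ N\mid c}\frac{K(-1,1,c)}{c}\,I_1\!\left(\frac{4\pi}{c}\right)$$
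*is irrational.*

**Corollary 4.** *Let $\mathbf K,\mathbf E$ be the complete elliptic integrals. Let $k^2\in\mathbb Q\cap(0,1)$ and $k'^2=1-k^2$. Then*
$$\frac{\mathbf E(k)}{\mathbf K(k)}-\frac{\mathbf E(k')}{\mathbf K(k')}$$
*is irrational unless $k^2=1/2$.*

These results follow from one inequality over number fields. For two conjugation-stable lattices put
$$\rho(\Lambda_1,\Lambda_2)=\frac{\sqrt{A_1A_2}}{2}\left(\frac1{\Omega_1^+\Omega_2^-}+\frac1{\Omega_1^-\Omega_2^+}\right).$$
This is unchanged by a real rescaling of either lattice.

Call an isogeny *normalized* if it pulls back $dx/y$ to $dx/y$. Any isogeny can be normalized by rescaling its target. For curves $E_j$ over a number field $L$ and an embedding $\iota:L\to\mathbb C$, let $\Lambda_j^\iota$ be the period lattices.

**Theorem 5.** *Let $E_1\to E_2$ be a normalized isogeny of non-CM curves over a number field $L$, and let $s_1\in L$. Let $V$ be the set of real embeddings $\iota$ with $\iota(s_1)=S(\Lambda_1^\iota)$. Then*
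$$\sum_{\iota\in V}\rho(\Lambda_1^\iota,\Lambda_2^\iota)\le 1.151\,[L:\mathbb Q].$$

**What is not proved.** We obtain irrationality, not transcendence, and only in weight two. For $E_1=E_2$ one has $\rho\le1$, so Theorem 5 does not settle a general curve without isogenies.

### The method

If $S$ is algebraic, the reduced theta function of $E_1\times E_2$ has algebraic Taylor coefficients. We form an $n\times n$ determinant of its derivatives in two directions depending on a slope $a$. This yields two coprime polynomials in $a$, whose resultant has logarithmic size at most about $n^4\log n$.

For an infinite family of slopes, both directions are spanned by periods. The polynomials are very small near these slopes. A slope coming from a period $\gamma$ lowers the logarithm of the resultant by a multiple of $n^4/|\gamma|^2$. These periods lie in two lattices of rank two, so the savings sum to a multiple of $n^4\log n$. Comparing the two constants proves Theorem 5.

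The determinant is the classical tau function of the two-dimensional Toda equation. Using a resultant of small polynomials goes back to Gelfond; see [LR] for versions with multiplicities. Our determinant estimate is in the spirit of Laurent's interpolation determinants.

## 2. Two coprime polynomials

We first record how $S$ behaves under isogeny. If $\Lambda_1\subset\Lambda_2$ has index $m$, then
$$S(\Lambda_2)=mS(\Lambda_1)+\sum_{0\ne u\in\Lambda_2/\Lambda_1}\wp(u;\Lambda_1).\tag{3}$$
Indeed, by (1) the function
$$\hat\zeta(z;\Lambda)=\zeta(z;\Lambda)-S(\Lambda)z-\pi\bar z/A$$
is $\Lambda$-periodic. The difference $\hat\zeta(z;\Lambda_2)-\sum_{u\in\Lambda_2/\Lambda_1}\hat\zeta(z+u;\Lambda_1)$ is entire and periodic, hence constant. Applying $\partial_z$ and letting $z\to0$ gives (3).

Until the end of §5 we use the hypotheses of Theorem 5 and assume $V\neq\emptyset$. Let $m$ be the degree of the isogeny. By (3) there is $s_2\in L$ with $\iota(s_2)=S(\Lambda_2^\iota)$ for every $\iota\in V$. Put
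$$\theta_j(z)=e^{-s_jz^2/2}\sigma(z;E_j)\in L[[z]],\qquad F(x_1,x_2)=\theta_1(x_1)\theta_2(x_2).$$
At every embedding of $L$, the function $F$ is entire and satisfies $|F(x)|\le Ce^{C|x|^2}$.

Weierstrass's recursion [DLMF, §23.9] gives
$$\sigma(z)=\sum_{i,j\ge0}a_{ij}\,(g_2/2)^i(2g_3)^j\frac{z^{4i+6j+1}}{(4i+6j+1)!},\qquad 3^{2i+3j}a_{ij}\in\mathbb Z .$$
By Leibniz's rule there is therefore an integer $D\ge1$ such that
$$D^k\theta_j^{(k)}(0)\in\mathcal O_L\qquad(k\ge0,\ j=1,2).\tag{4}$$

When working at an embedding $\iota\in V$, we omit it from the notation and put
$$\Lambda=\Lambda_1\times\Lambda_2,\qquad H(x,y)=\frac{\pi}{A_1}(x_1\bar y_1+mx_2\bar y_2).$$
Since $A_1=mA_2$, equation (1) and the transformation law of $\sigma$ give
$$F(x+\gamma)=\pm e^{H(x,\gamma)+H(\gamma,\gamma)/2}F(x)\quad(\gamma\in\Lambda),\qquad |F(x)|\le Ce^{H(x,x)/2}.\tag{5}$$
The second statement holds because $|F(x)|e^{-H(x,x)/2}$ is periodic.

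### The determinant

For a power series $f(z,w)$ set
$$\mathcal D_n[f]=\det\big(\partial_z^i\partial_w^jf(0,0)\big)_{0\le i,j<n},\qquad d=n(n-1).$$
Row and column operations give
$$\mathcal D_n\big[f_1(z)f_2(w)f(\lambda z,\lambda'w)\big]=\big(f_1(0)f_2(0)\big)^n(\lambda\lambda')^{d/2}\,\mathcal D_n[f].\tag{6}$$
Define
$$X_a=(1,a),\qquad Y_a=(ma,1),\qquad W_n(a;x)=\mathcal D_n\big[F(x+zX_a+wY_a)\big].$$
Then $W_n$ is a polynomial in $a$ of degree at most $d$. At an embedding in $V$ we have
$$H(Y_a,X_a)=\frac{\pi m}{A_1}(a+\bar a),\tag{7}$$
and (5) and (6) show that $W_n(a;\cdot)$ transforms under $\Lambda$ exactly as $F^n$ does.

**Lemma 6.** *The polynomials*
$$P_{ij}(a)=\partial_{x_1}^i\partial_{x_2}^jW_n(a;0)\in L[a],\qquad 0\le i,j\le n,$$
*have no common nonzero root.*

*Proof.* Work at an embedding in $V$, and fix $a\in\mathbb C^\times$. We first show that no $W_n=W_n(a;\cdot)$ vanishes identically.

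Let $\partial_X,\partial_Y$ be the derivatives along $X_a,Y_a$. With $W_0=1$, Jacobi's determinant identity reads
$$W_{n+1}W_{n-1}=W_n\,\partial_X\partial_YW_n-\partial_XW_n\,\partial_YW_n.$$
We have $W_1=F\not\equiv0$. Suppose $W_n\not\equiv0$ and $W_{n+1}\equiv0$. Then $\partial_X(\partial_YW_n/W_n)=0$, so
$$\partial_YW_n/W_n=\Psi(x_2-ax_1)$$
for a meromorphic function $\Psi$ on $\mathbb C$. The transformation law gives
$$\Psi(z+\gamma_2-a\gamma_1)=\Psi(z)+nH(Y_a,\gamma)\qquad(\gamma\in\Lambda).\tag{8}$$

If $a\in\mathbb Q$, some nonzero $\gamma\in\Lambda$ is a multiple of $X_a$. Then (8) forces $H(Y_a,X_a)=0$, contrary to (7).

If $a\notin\mathbb Q$, the group $\Lambda_2+a\Lambda_1$ is not discrete, because the curves have no CM. Its elements are periods of $\Psi'$, so $\Psi'$ is a constant $c$. Thus $c(\gamma_2-a\gamma_1)=nH(Y_a,\gamma)$ on $\Lambda$, and by real linearity on $\mathbb C^2$. The left side is complex linear in $\gamma$, while the right side is antilinear and nonzero. This is again a contradiction.

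A nonzero entire function transforming like $\theta_j^n$ vanishes to order at most $n$ at $0$. Otherwise its quotient by $\theta_j^n$ would be an entire elliptic function with a zero. Applying this in $x_1$ gives $i\le n$ with $\partial_{x_1}^iW_n(0,x_2)\not\equiv0$. That function transforms like $\theta_2^n$, so $P_{ij}(a)\neq0$ for some $j\le n$. ∎

**Proposition 7.** *For each $n\geq2$ there are coprime polynomials $P,Q\in L[a]$ of degree exactly $d$ such that*
$$\sum_{\iota:L\to\mathbb C}\log|\iota\operatorname{Res}(P,Q)|\ge-O(n^4).\tag{9}$$
*At every embedding, the function $M(a)=\max(|P(a)|,|Q(a)|)$ satisfies*
$$M(a)\le e^{O(n^2)}\max(|a|,|a|^{-1})^{d}\sup_{|x_1|,|x_2|\le1}|W_n(a;x)|\qquad(a\ne0),\tag{10}$$
$$\log M(a)\le\tfrac12n^2\log n+d\log^+|a|+O(n^2)\qquad(a\in\mathbb C).\tag{11}$$

*Proof.* Choose $P^*$ among the $P_{ij}$ with $P^*(1)\neq0$, and put $P=a^{d-\deg P^*}P^*$.

Let $a^e$ be the largest power of $a$ dividing every $P_{ij}$. By Lemma 6, the polynomials $a^{-e}P_{ij}$ have no common root. There are therefore integers $0\le t_{ij}\le d$ such that
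$$Q^*=a^{-e}\sum t_{ij}P_{ij}$$
vanishes at no root of $P$. Indeed, a product of at most $d$ nonzero linear forms in the $t_{ij}$ cannot vanish on this whole grid. Put $Q=(a-1)^{d-\deg Q^*}Q^*$. Then $P$ and $Q$ are coprime of degree $d$.

Each term of $P_{ij}$ involves derivatives of $\theta_1,\theta_2$ of total order $d+i+j$. By (4), both $D^{d+2n}P$ and $D^{d+2n}Q$ have integral coefficients. Their resultant is a nonzero algebraic integer, which gives (9). Cauchy's inequality in $x$ gives (10).

For $|a|=1$ and $|x_1|,|x_2|\le1$, apply Cauchy's inequality on $|z|=|w|=\sqrt n$. The $(i,j)$ entry of the determinant $W_n$ is at most
$$i!\,j!\,n^{-(i+j)/2}e^{O(n)}\le n^{(i+j)/2}e^{O(n)}.$$
Hence $|W_n|\le n^{d/2}e^{O(n^2)}$. This proves (11) on the unit circle. The maximum principle, applied inside and outside the circle, proves it everywhere. ∎

## 3. An extremal problem

For $v>0$ define
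$$\phi(v)=\inf\Big\{\sum_{k\ge0}\big(vkx_k+\tfrac13x_k^3\big):\ x_k\ge0,\ \sum_{k\geq 0}x_k=1\Big\},$$
and put $\phi(0)=0$.

**Lemma 8.** *The function $\phi$ is continuous, concave, nondecreasing, and constant for $v\geq1$. On $(0,1]$ one has $\phi(v)\asymp v^{2/3}$. The integral $\kappa=\int_0^1\phi'(v)^2dv$ is finite, and $3\kappa>0.869$.*

*Proof.* Concavity and monotonicity are immediate from the definition. For $t\ge1$ put
$$T(t)=\sum_{k\ge0}(t-k)_+^{1/2},\qquad R(t)=\sum_{k\ge0}(t-k)_+^{3/2}.$$
Then $R'=\frac32T$, $T\asymp t^{3/2}$ and $R\asymp t^{5/2}$. The substitution $v=T^{-2}$ parametrizes $(0,1]$.

The vector $x_k=(t-k)_+^{1/2}/T$ satisfies $vk+x_k^2\ge vt$, with equality whenever $x_k>0$. By convexity it is a minimizer. In the same way, $x_0=1$ gives a minimizer for $v\ge1$. Consequently, for $0<v<1$,
$$\phi(v)=\frac t{T^2}-\frac{2R}{3T^3},\qquad \phi'(v)=t-\frac RT.$$
Since $R/(3T^3)\le\phi(v)\le t/T^2$, we have $\phi(v)\asymp t^{-2}\asymp v^{2/3}$.

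Direct differentiation gives
$$\Big(t-\frac RT\Big)^2\frac{2T'}{T^3}=\frac{d}{dt}\Big(-\frac{t^2}{T^2}+\frac{4tR}{3T^3}-\frac{R^2}{2T^4}\Big)+\frac{R}{6T^3}.$$
The expression being differentiated equals $-1/6$ at $t=1$ and tends to $0$ at infinity. Therefore
$$\kappa=\frac16+\frac16\int_1^\infty\frac R{T^3}\,dt<\infty .$$

On $(j-1,j)$ exactly $j$ of the $x_k$ are nonzero, so $R/T^3=\sum x_k^3\ge j^{-2}$. On $(1,2)$ we have more precisely $R/T^3=\frac14+\frac34T^{-4}$ and $t=\frac14(T+T^{-1})^2$. Thus
$$\int_1^2T^{-4}dt=\frac12\int_1^{1+\sqrt2}(T^{-3}-T^{-7})\,dT=0.12419\ldots,$$
and
$$3\kappa\ge\frac12\Big(\frac{\pi^2}6+\frac34\cdot0.12419\Big)>0.869.\qquad∎$$

## 4. Smallness at the periodic slopes

Fix an embedding in $V$, write $\rho=\rho(\Lambda_1,\Lambda_2)$, and fix $0<\delta<1/4$. Implied constants may depend on $\delta$ and on the data of Theorem 5, but on nothing else. We always assume $n$ is large.

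### The slopes

Consider the two sublattices
$$\Pi_+=\mathbb Z\Omega_1^+\times\mathbb Z\,i\Omega_2^-,\qquad \Pi_-=\mathbb Z\,i\Omega_1^-\times\mathbb Z\Omega_2^+$$
of $\Lambda$. Let $\mathcal G$ be the set of primitive vectors of $\Pi_+$ or $\Pi_-$ with both coordinates nonzero, taken up to sign. For $\gamma\in\mathcal G$ put
$$b_\gamma=\gamma_2/\gamma_1,\qquad h(\gamma)=H(\gamma,\gamma).$$

Let $y=\Omega_1^-/\Omega_1^+$. Since there is no CM, $y^2$ is irrational. The map $\gamma\mapsto b_\gamma$ is therefore a bijection from $\mathcal G$ onto the disjoint union $iy\,\mathbb Q^\times\cup iy^{-1}\mathbb Q^\times$. If $b_\gamma=iy^{\pm1}r$, then $h(\gamma)$ is comparable to the square of the height of $r$.

Define an involution $\gamma\mapsto\gamma'$ of $\mathcal G$ by $b_{\gamma'}=1/(mb_\gamma)$. For $b=b_\gamma$, the vector $\gamma$ is parallel to $X_b$ and $\gamma'$ is parallel to $Y_b$. Since $b$ is purely imaginary, (7) and the height comparison give
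$$H(\gamma',\gamma)=0,\qquad h(\gamma')\asymp h(\gamma).\tag{12}$$

Set
$$\mathcal G_n=\{\gamma\in\mathcal G:h(\gamma)\le n^{1-\delta}\},\qquad \alpha_\gamma=\frac{\pi^2}{h(\gamma)}+\frac{\pi^2}{h(\gamma')},\qquad u_\gamma=\frac{\alpha_\gamma n^2}4.$$
For $\gamma\in\mathcal G_n$ we have $u_\gamma\gg n^{1+\delta}$ and $n^{-1/2}\le|b_\gamma|\le n^{1/2}$.

For the quadratic form $h$, the lattice $\Pi_\pm$ has covolume $\pi\Omega_1^\pm\Omega_2^\mp/\sqrt{A_1A_2}$. Primitive vectors up to sign have density $3/\pi^2$, so
$$\#\{\gamma\in\mathcal G:h(\gamma)\le B\}\sim\frac{6\rho}{\pi^2}B.$$
Partial summation and (12) give
$$\#\mathcal G_n=O(n^{1-\delta}),\qquad \sum_{\gamma\in\mathcal G_n}u_\gamma=\big(3\rho(1-\delta)+o(1)\big)\,n^2\log n.\tag{13}$$

We also need the slopes to be separated. Masser [Ma, Theorem I] proved the following. If $\tau$ is a ratio of fundamental periods of a non-CM curve over $\overline{\mathbb Q}$ and $\varepsilon>0$, then
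$$|\tau-\beta|\gg\exp\big(-(\log B)^{3+\varepsilon}\big)$$
for algebraic $\beta$ of bounded degree and height at most $B$.

The number $iy$ is a rational affine transform of such a $\tau$. Taking $\beta$ quadratic gives a lower bound for $|y^2-r'/r|$, and hence for the distance between slopes $iyr$ and $iy^{-1}r'$. Two distinct slopes from $\mathcal G_n$ in the same family have distance $\gg1/n$. It follows that the discs
$$\mathbb D_\gamma=\{a:|a-b_\gamma|<e^{-(\log n)^4}\},\qquad\gamma\in\mathcal G_n,$$
are pairwise disjoint.

### The local estimate

**Proposition 9.** *If $\gamma\in\mathcal G_n$, $u\ge n$ and $|a-b_\gamma|\le e^{-u}$, then*
$$\log M(a)\le-(1-2\delta)\,n\,u_\gamma\,\phi(u/u_\gamma).$$

*Proof.* Write $h=h(\gamma)$, $h'=h(\gamma')$, $\alpha=\alpha_\gamma$ and $\mathbf e(z)=e^{2\pi iz}$.

*Step 1: Fourier expansion.* Put
$$G(Z,Z')=F(Z\gamma+Z'\gamma')\,e^{-hZ^2/2-h'Z'^2/2}.$$
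By (5) and (12), $G$ changes at most by a sign when either variable is increased by $1$. Also
$$|G|\le C\exp\big(h(\operatorname{Im}Z)^2+h'(\operatorname{Im}Z')^2\big).$$
Hence $G=\sum c_{pp'}\,\mathbf e(pZ+p'Z')$, where each index runs over $\mathbb Z$ or over $\mathbb Z+\frac12$. Computing $c_{pp'}$ on the lines $\operatorname{Im}Z=-\pi p/h$ and $\operatorname{Im}Z'=-\pi p'/h'$ gives
$$|c_{pp'}|\le C\exp(-\vartheta\alpha p^2-\vartheta'\alpha p'^2),\qquad \vartheta=\frac{\pi^2}{h\alpha},\quad\vartheta'=\frac{\pi^2}{h'\alpha}.\tag{14}$$
Here $\vartheta+\vartheta'=1$, and both are $\gg1$ by (12).

*Step 2: perturbing the slope.* Decomposing in the orthogonal basis $\gamma,\gamma'$, we get
$$X_a=\lambda(\gamma+\epsilon\gamma'),\qquad Y_a=\lambda'(\gamma'+\epsilon'\gamma),$$
with $\lambda,\lambda'=O(1)$ and $\epsilon,\epsilon'=O(\sqrt n\,e^{-u})$. Put $\beta=h\epsilon'+h'\epsilon$ and $u_1=(1-\delta)u$. Since $u\ge n$,
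$$|\epsilon|,\ |\epsilon'|,\ |\beta|\le e^{-u_1}.$$

Let $|x_1|,|x_2|\le1$, and write $x=Z_0\gamma+Z_0'\gamma'$. Then $h|Z_0|^2+h'|Z_0'|^2=O(1)$. Substitute
$$Z=Z_0+z+\epsilon'w,\qquad Z'=Z_0'+w+\epsilon z.$$
The only term of $\frac12(hZ^2+h'Z'^2)$ involving both $z$ and $w$ is $\beta zw$. Thus (6) gives
$$|W_n(a;x)|\le e^{O(n^2)}\,|\mathcal D_n[f]|,$$
where
$$f=e^{\beta zw}G(Z,Z')=\sum_{p,p'}c_{pp'}\,\mathbf e(pZ_0+p'Z_0')\,\mathbf e(pz)\,\mathbf e(p'w)\,e^{\beta zw+2\pi i(p'\epsilon z+p\epsilon'w)}.$$

Expand the last exponential in powers of $z$ and $w$. Bound its coefficients by Cauchy's inequality on $|z|=e^{\vartheta u_1}$, $|w|=e^{\vartheta'u_1}$, where its modulus is at most $e^{1+2\pi|p|+2\pi|p'|}$. Together with (14), this gives
$$f=\sum_{k,p,k',p'}B_{(k,p),(k',p')}\;z^k\mathbf e(pz)\;w^{k'}\mathbf e(p'w),$$
$$|B_{(k,p),(k',p')}|\le C\exp\Big(-\vartheta(u_1k+\alpha p^2)-\vartheta'(u_1k'+\alpha p'^2)+C|p|+C|p'|\Big).$$

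*Step 3: expanding the determinant.* For $i<n$, the $i$-th derivative of $z^k\mathbf e(pz)$ at $0$ vanishes when $k\ge n$. It is always at most $n!\,e^{2\pi|p|}$ in absolute value. Apply the Cauchy–Binet formula on both sides of $B$; all sums converge absolutely. After enlarging $C$, we obtain
$$|\mathcal D_n[f]|\le e^{O(n^2\log n)}\,\Sigma(\vartheta)\,\Sigma(\vartheta'),$$
$$\Sigma(\vartheta)=\sum_{\mathcal S}\ \prod_{(k,p)\in\mathcal S}e^{-\vartheta(u_1k+\alpha p^2)+C|p|}.$$
Here $\mathcal S$ runs over sets of $n$ *distinct* pairs $(k,p)$, with $0\le k<n$ and $p$ in the relevant coset of $\mathbb Z$.

Suppose $\mathcal S$ has $n_k$ elements with first coordinate $k$. The squares of $n_k$ distinct elements of a coset of $\mathbb Z$ sum to at least $(n_k^3-n_k)/12$. Using the vector $(n_k/n)_k$ in the definition of $\phi$, we find
$$\sum_{(k,p)\in\mathcal S}(uk+\alpha p^2)\ge\sum_k\Big(ukn_k+\frac{\alpha n_k^3}{12}\Big)-\frac{\alpha n}{12}\ge nu_\gamma\phi(u/u_\gamma)-O(n).$$

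Since $1/\alpha=O(n)$, we have $(C+1)|p|\le\delta\vartheta\alpha p^2+O(n)$. Also $\sum_{\mathcal S}\prod e^{-|p|}\le(3n)^n$. Hence
$$\log\Sigma(\vartheta)\le-\vartheta(1-\delta)\,nu_\gamma\phi(u/u_\gamma)+O(n^2),$$
and likewise for $\vartheta'$. Using $\vartheta+\vartheta'=1$ and (10), we get
$$\log M(a)\le-(1-\delta)\,nu_\gamma\phi(u/u_\gamma)+O(n^2\log n).$$

Finally, Lemma 8 gives
$$nu_\gamma\phi(u/u_\gamma)\ge nu_\gamma\phi(n/u_\gamma)\gg n^{5/3}u_\gamma^{1/3}\gg n^{2+\delta/3}.$$
This absorbs the error term. ∎

## 5. Proof of Theorem 5

Let $\nu_{b,r}$ be the uniform probability measure on the circle $|z-b|=r$. Its logarithmic potential is
$$\int\log|a-z|\,d\nu_{b,r}(z)=\log\max(|a-b|,r).$$

**Lemma 10.** *Let $\mu$ be a finite nonnegative combination of such measures, of total mass $d$, and let $U$ be its potential. Suppose $P,Q\in\mathbb C[a]$ have degree $d$ and satisfy $\log|P|,\log|Q|\le B+U$ on $\mathbb C$ for a constant $B$. Then*
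$$\log|\operatorname{Res}(P,Q)|\le2dB+\int U\,d\mu.$$

*Proof.* Write $P=p_0\prod_{i=1}^d(a-z_i)$. Then
$$\log|\operatorname{Res}(P,Q)|=d\log|p_0|+\sum_i\log|Q(z_i)|\le dB+d\log|p_0|+\sum_iU(z_i).$$
The right side equals $dB+\int\log|P|\,d\mu$. Now apply the bound for $P$. ∎

At an arbitrary embedding, (11) and Lemma 10 with $\mu=d\,\nu_{0,1}$ give
$$\log|\operatorname{Res}(P,Q)|\le n^4\log n+O(n^4).\tag{15}$$
We improve this at the embeddings in $V$.

Piecewise linear interpolation of the concave function $(1-2\delta)\phi$, on a sufficiently fine partition of $[0,1]$, gives a function
$$\psi(v)=\sum_{j=1}^Jc_j\min(v,v_j),\qquad c_j\ge0,\quad v_j>0,$$
such that $\psi\le(1-2\delta)\phi$ and
$$\kappa_\delta:=\int_0^1\psi'(v)^2dv=\sum_jc_j\psi(v_j)\ge(1-2\delta)^2\kappa-\delta.$$
This is possible because the derivatives of the interpolants converge in $L^2$. Fix $\psi$ independently of $n$, and put $c=\sum c_j$.

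Fix an embedding in $V$. For $\gamma\in\mathcal G_n$ define
$$\mu_\gamma=n\sum_jc_j\,\nu_{b_\gamma,\ \exp(-u_\gamma v_j)}.$$
This measure has mass $cn$ and is supported in $\mathbb D_\gamma$. Its potential $U_\gamma$ satisfies
$$U_\gamma(a)=-nu_\gamma\psi(u/u_\gamma)\qquad\text{if }|a-b_\gamma|=e^{-u}\le1,\tag{16}$$
$$U_\gamma(a)=cn\log|a-b_\gamma|=cn\big(\log^+|a|+O((\log n)^4)\big)\qquad\text{if }a\notin\mathbb D_\gamma.$$

By (13), the total mass of these measures is $d_0=O(n^{2-\delta})$, which is less than $d$. Put
$$\mu=(d-d_0)\,\nu_{0,1}+\sum_{\gamma\in\mathcal G_n}\mu_\gamma.$$
Let $U^*$ equal $U_\gamma$ on each disc $\mathbb D_\gamma$, and zero elsewhere. Then $U^*\le0$, and the potential $U$ of $\mu$ satisfies, uniformly on $\mathbb C$,
$$U(a)=d\log^+|a|+U^*(a)+O(n^2).\tag{17}$$

We claim that
$$\log M(a)\le\tfrac12n^2\log n+U(a)+O(n^2)\qquad(a\in\mathbb C).\tag{18}$$
If $|a-b_\gamma|\le e^{-n}$ for some $\gamma\in\mathcal G_n$, then Proposition 9 and (16) give $\log M(a)\le U^*(a)$. Otherwise $U^*(a)\ge-cn^2$, because $\psi(v)\le cv$, and we use (11). In both cases (18) follows from (17).

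Next, $d\int\log^+|a|\,d\mu=O(d\,d_0\log n)=O(n^4)$. Therefore (16) and (17) give
$$\int U\,d\mu\le\sum_{\gamma\in\mathcal G_n}\int U_\gamma\,d\mu_\gamma+O(n^4)=-\kappa_\delta\,n^2\sum_{\gamma\in\mathcal G_n}u_\gamma+O(n^4).$$
Combining this with (13), (18) and Lemma 10, we obtain
$$\log|\operatorname{Res}(P,Q)|\le\big(1-3(1-\delta)\kappa_\delta\,\rho+o(1)\big)\,n^4\log n.\tag{19}$$

Sum (19) over $V$ and (15) over the remaining embeddings, and compare with (9). Letting $n\to\infty$ and then $\delta\to0$ gives
$$3\kappa\sum_{\iota\in V}\rho(\Lambda_1^\iota,\Lambda_2^\iota)\le[L:\mathbb Q].$$
By Lemma 8, $1/(3\kappa)<1/0.869<1.151$. This proves Theorem 5. ∎

## 6. Applications

### Proof of Theorem 1

By (3) and $S(c\Lambda)=c^{-2}S(\Lambda)$, rationality of $S$ is invariant under $\mathbb Q$-isogeny. We may therefore assume that $E$ itself satisfies one of (a)–(d). Let $\Lambda$ be its lattice, and suppose $S(E)\in\mathbb Q$.

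*Cases (c) and (d).* The kernel of the isogeny is cyclic of odd prime power order $m$. Complex conjugation acts on it by $\pm1$, so it is generated by $\Omega^+/m$ or by $i\Omega^-/m$. Passing to the quotient divides $A$ and one of $\Omega^\pm$ by $m$, and leaves the other unchanged. Thus
$$\rho=\frac{A}{\Omega^+\Omega^-}\cdot\frac{m^{1/2}+m^{-1/2}}2.$$
The first factor is $1$ for positive discriminant and $1/2$ for negative discriminant. Hence $\rho\ge2/\sqrt3>1.154$ in case (c), and $\rho\ge1.3$ in case (d). Both contradict Theorem 5 with $L=\mathbb Q$.

*Cases (a) and (b).* We reduce to the situation in which
$$\Lambda=\mathbb Z\Omega^++\mathbb Z\,i\Omega^-$$
and the two-torsion point $(\Omega^++i\Omega^-)/2$ is rational. This already holds in case (a).

In case (b), the lattice is $\mathbb Z\Omega^++\mathbb Z(\Omega^++i\Omega^-)/2$, and the rational point of order two is the unique real one, $\Omega^+/2$. The quotient by this point has lattice $\mathbb Z\Omega^+/2+\mathbb Z\,i\Omega^-/2$. The kernel of the dual isogeny is generated by $(\Omega^++i\Omega^-)/4$. So the quotient is of the required kind, and we replace $E$ by it.

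Now $L=\mathbb Q(E[2])$ is $\mathbb Q$ or a real quadratic field. Let $C_1,C_2$ be the other two subgroups of order two, and put $E_j=E/C_j$. The composite $E_1\to E\to E_2$ is defined over $L$; normalize it. By (3), there is $s_1\in L$ with $\iota(s_1)=S(\Lambda_1^\iota)$ at every embedding of $L$.

At each embedding the two lattices are, in some order, real multiples of
$$\mathbb Z\,\Omega^+/2+\mathbb Z\,i\Omega^-\qquad\text{and}\qquad\mathbb Z\,\Omega^++\mathbb Z\,i\Omega^-/2.$$
Thus $\rho=\frac12(2+\frac12)=\frac54$ at every embedding. This contradicts Theorem 5. ∎

### Proof of Corollary 2

We use the Weierstrass mock modular form introduced by Guerzhoy and developed in [AGOR]. Let $N$ be the level of $g$, and put $\mathcal E=\sum a_nq^n/n$. The Eichler–Shimura construction gives a lattice $\Lambda$ with rational invariants such that $\mathcal E$ induces a morphism
$$\varphi:X_0(N)\to\mathbb C/\Lambda$$
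over $\mathbb Q$. The target is $\mathbb Q$-isogenous to $E$, so $S(\Lambda)$ is irrational. The function
$$\hat Z=\zeta(\mathcal E;\Lambda)-S(\Lambda)\,\mathcal E-\frac\pi A\,\overline{\mathcal E}$$
is $\Gamma_0(N)$-invariant and harmonic away from its poles.

At the origin, $\zeta$ has the same polar part as $-\wp'/(2\wp)$, which is a rational function over $\mathbb Q$. The polar parts of $\hat Z$ along $\varphi^{-1}(0)$ are therefore defined over $\mathbb Q$. Since $X_0(N)\setminus\{\infty\}$ is affine, there is $R\in\mathbb Q(X_0(N))$ such that $\hat Z-R$ has no pole outside $\infty$.

We have $\xi_0\hat Z=4\pi^2g/A$ and
$$A\deg\varphi=4\pi^2\int_{X_0(N)}|g|^2\,dx\,dy.$$
Hence there is $r\in\mathbb Q^\times$ such that $f-r(\hat Z-R)$ is killed by $\xi_0$. This difference is a modular function with no pole outside $\infty$. Its principal part, including the constant term, is rational. Such a function is determined by its principal part, so it is defined over $\mathbb Q$.

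Since $\zeta(\mathcal E;\Lambda)$ and $R$ have rational $q$-expansions, we conclude that
$$c_f^+(n)\in-\frac{r\,a_n}{n}\,S(\Lambda)+\mathbb Q\qquad(n\ge1).$$
The corollary follows. ∎

### Proof of Corollary 3

By [BOR, Proposition 6.2], the series is the coefficient of $q$ in the holomorphic part of the Maass–Poincaré series $Q(-1,2,N;z)$. This function has polar part $q^{-1}$ at $\infty$ and is bounded at the other cusps.

For the listed levels, $X_0(N)$ has genus one and $\varphi$ is an isomorphism. Thus $Q(-1,2,N;z)-\hat Z$ is bounded and harmonic, hence constant. The series therefore lies in $-S(\Lambda)+\mathbb Q$.

By the tables in [Cr], these curves have no CM. They satisfy (a) for $N=15,21,24$ and (b) for $N=14,17,20$. The isogeny class of conductor $11$ satisfies (d). ∎

### Proof of Corollary 4

Take $y^2=4(x-e_1)(x-e_2)(x-e_3)$ with
$$e_1=\frac{2-k^2}3,\qquad e_2=\frac{2k^2-1}3,\qquad e_3=-\frac{1+k^2}3.$$
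The classical formulas are $\Omega^+=2\mathbf K(k)$, $\Omega^-=2\mathbf K(k')$, and
$$\frac{\eta(\Omega^+)}{\Omega^+}=\frac{\mathbf E(k)}{\mathbf K(k)}-e_1,\qquad\frac{\eta(i\Omega^-)}{i\Omega^-}=-\frac{\mathbf E(k')}{\mathbf K(k')}-e_3.$$
By (2), the number in question is $2S-e_2$.

The discriminant of the curve is a square, so $j-1728$ is a rational square. Among the thirteen rational CM invariants, only $j=1728$ has this property. For $0<k^2<1$, that value corresponds to $k^2=1/2$. In every other case Theorem 1(a) applies. ∎
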